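\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\La}{\Lambda}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbF}{\mathbb F}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\calB}{\mathcal B}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calI}{\mathcal I}
\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\calZ}{\mathcal Z}
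\newcommand{\Fl}{{\mathcal F\ell}}
\newcommand{\rH}{\mathrm H}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\uHom}{\underline{\on{Hom}}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Perf}{\on{Perf}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Def}{\on{Def}}
\newcommand{\Mon}{\on{Mon}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\Modgr}{\mathrm{Mod}^{\mathrm{gr}}}
\newcommand{\xcoch}{\mathbb X_\bullet}
\newcommand{\xch}{\mathbb X^\bullet}

\title[Integral derived Satake for ramified groups]{The derived geometric Satake correspondence for ramified groups, with integral coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over $k(\!(t)\!)$, possibly wildly ramified. We describe the derived Hecke category of a special parahoric of $G$, as a monoidal $\infty$-category, in terms of the inertia invariants of the dual group. The coefficients are $\bbQ_\ell$, or $\bbZ_\ell$ and $\bbF_\ell$ away from explicit small primes. The main step is a formality theorem over $\bbZ_\ell$.
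\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
The geometric Satake correspondence \cite{MV} realizes representations of the Langlands dual group as perverse sheaves. We begin with its ramified form. Let $k$ be an algebraically closed field, $F=k(\!(t)\!)$, and $I=\on{Gal}(F^s/F)$. Let $G$ be a connected reductive group over $F$ and $v$ a special vertex of its building. We write $K\subset LG$ for the jet group of the parahoric group scheme $\underline G_v$, and $\Fl_v=LG/K$. Fix a prime $\ell\neq\on{char}k$, and let $\La$ be $\bbQ_\ell$, $\bbZ_\ell$ or $\bbF_\ell$. The group $I$ acts on the dual group $G^\vee$ over $\La$ through a finite group $\bar I$ of pinned automorphisms. Put
\[H=(G^\vee)^I,\qquad \fh=\on{Lie}H.\]
If $\calP_v$ is the category of $K$-equivariant perverse $\La$-sheaves on $\Fl_v$, there is a monoidal equivalence
\begin{equation}\label{abelian}
\calS:\Rep(H)\simeq\calP_v.
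\end{equation}
For tamely ramified $G$ and coefficients of characteristic zero this is the main theorem of Zhu \cite{Z1}. Richarz \cite{Rz} removed the tameness assumption, Achar--Louren\c{c}o--Richarz--Riche \cite{ALRR2} treated $\bbZ_\ell$ and $\bbF_\ell$, and van den Hove \cite{vdH} gave a motivic version.

These results describe only the heart of the equivariant derived category
\[\calD_v=D^b_K(\Fl_v,\La),\]
which is a monoidal stable $\infty$-category under convolution. With coefficients of characteristic zero, $\calD_v$ was determined by Bezrukavnikov--Finkelberg \cite{BF} for split groups, and recently by Chen \cite{Ch} for twisted loop groups over $\mathbb C$. For other coefficients, the results we know concern split groups. Zhu \cite{Z3} computed certain morphisms over the integers. Riche \cite{Ri} described the homotopy category of complexes of parity sheaves in very good characteristic, and left open its comparison with the actual derived category. A description of the derived category for split groups was announced as work in progress by Arinkin and Bezrukavnikov \cite{Ar}.

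In this paper we determine $\calD_v$ for every $G$, with all three kinds of coefficients.

\begin{dfn}
The prime $\ell$ is \emph{admissible} if it is odd, does not divide $|\bar I|$, and there is a central isogeny of degree prime to $\ell$ onto $H^\circ$ from a product of a split torus, general linear groups, and simply connected almost simple groups for which $\ell$ is very good.
\end{dfn}

The last condition holds whenever $\ell$ is very good for $H^\circ$. For $\mathrm{GL}_n$, and for ramified unitary groups (tame or wild), every odd $\ell\ne\on{char}k$ is admissible.

Regard $\Sym(\fh[-2])$ as a dg algebra with zero differential. Let $\Perf^H(\Sym(\fh[-2]))$ be the thick subcategory of the derived $\infty$-category of $H$-equivariant dg modules generated by the modules $V\otimes\Sym(\fh[-2])$, $V\in\Rep(H)$. It is monoidal under the tensor product over $\Sym(\fh[-2])$.

\begin{thm}\label{main}
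Assume that $\La=\bbQ_\ell$, or that $\ell$ is admissible and $\La$ is $\bbZ_\ell$ or $\bbF_\ell$. There is an equivalence of $\La$-linear monoidal stable $\infty$-categories
\[\Perf^H(\Sym(\fh[-2]))\simeq\calD_v\]
which sends $V\otimes\Sym(\fh[-2])$ to $\calS(V)$, functorially in $V\in\Rep(H)$.
\end{thm}

For $\bbZ_\ell$ and $\bbF_\ell$ we know of no earlier written proof, even for split semisimple $G$. For $\bbQ_\ell$ the theorem extends \cite{BF,Ch} to all residue characteristics and to wild ramification. The equivalence \eqref{abelian} is an input to our proof.

\begin{cor}\label{cor}
Keep the assumptions of Theorem \ref{main}.

(i) For all $V,W\in\Rep(H)$,
\[\Hom_{\calD_v}(\calS(V),\calS(W)[n])\simeq\bigoplus_{i+2m=n}\Ext^i_H(V,W\otimes\Sym^m\fh).\]

(ii) Up to monoidal equivalence, $\calD_v$ does not depend on $v$. If $H$ is connected, it is equivalent to the derived Satake category of the split group dual to $H$.
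\end{cor}

\begin{rmk}
(i) Some restriction on $\ell$ is necessary. Let $G$ be a ramified $\mathrm{SU}_{2m+1}$, with $m\geq1$ and $\on{char}k\neq2$. It has special parahorics with reductive quotients $\mathrm{SO}_{2m+1}$ and $\mathrm{Sp}_{2m}$. The self-extensions of the unit of $\calD_v$ form the cohomology of the classifying stack of this quotient. With $\bbF_2$-coefficients, its degree two part is nonzero in the first case and zero in the second. So Corollary \ref{cor} (ii) fails for $\ell=2$, although \eqref{abelian} holds. For these groups our range of primes is exact. We do not claim this in general.

(ii) Our equivalence depends on choices. We do not treat loop rotation, or local fields of mixed characteristic (for comparisons with the latter, see \cite{BC}).
\end{rmk}

The proof has two parts. First we show that tilting modules correspond to parity sheaves, and we compute the extensions between them. This is a ramified and integral version of the theorem of \cite{Ri}, obtained by a different argument. Then we prove that the monoidal $\infty$-category of parity sheaves is formal. In characteristic zero one does this by splitting complexes according to Frobenius weights. That is not possible over $\bbZ_\ell$, because distinct powers of $q$ can be congruent modulo $\ell$. Instead we use a sequence of obstruction classes, the $n$th of which is killed by $q^n-1$. They lie in Ext groups of the Drinfeld center, and the key fact (Theorem \ref{torsionfree}) is that these particular groups are torsion free.

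That torsion-free obstruction groups allow one to extend formality from a generic fiber is an idea of Kaledin and Lunts \cite{Lun}; see also \cite{BB,Em}. Horel \cite{Ho} used obstruction theory to prove formality of $E_2$-algebras with even polynomial cohomology, which is the analogue of our problem without the group $H$.

Sections \ref{reminder}--\ref{ext} contain the first part of the proof. The obstruction groups are studied in \S\ref{center} and the obstruction theory is set up in \S\ref{deform}. Theorem \ref{main} is proved in \S\ref{proof}.

\medskip
\noindent{\bf Notations.} Representations in $\Rep(H)$ are finitely generated over $\La$. Sheaves are \'etale and constructible, with finite-dimensional support. The monoidal $\infty$-category $\calD_v$ is defined by the six operations on stacks \cite{LZ}. We write $h\mathcal C$ for the homotopy category of $\mathcal C$. An auxiliary $\bbZ$-grading is called a \emph{weight}. For a graded module we put $N\{m\}_j=N_{j+m}$, and for a complex of sheaves $\calF\{m\}=\calF(m)[2m]$. Tate twists are suppressed where no Galois action is involved. We write $\Sigma=\Sym\fh$, with $\Sigma^m=\Sym^m\fh$ in weight $m$ and cohomological degree zero.

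Until the end of \S\ref{proof}, either $\La=\Bbbk=\bbQ_\ell$, or $\ell$ is admissible, $\La=\bbZ_\ell$ and $\Bbbk=\bbF_\ell$.

\section{Reminders on the abelian Satake category}\label{reminder}
Here we fix the notation and state the known results that we use.

Let $A\subset G$ be a maximal split torus whose apartment contains $v$. Let $T$ be its centralizer, $B\supset T$ a Borel subgroup, and $W_0$ the relative Weyl group. We also write $A$ for the $k$-torus of constant loops in $K$. Put $X=\xcoch(T)_I$, and let $Q\subset X$ be the coinvariants of the coroot lattice. The group $Q$ is torsion free.

The following facts are in \cite{PR,Z1,Rz,ALRR2}. The $A$-fixed points $s_\mu$ of $\Fl_v$ are indexed by $\mu\in X$, and the components by $X/Q$. The $K$-orbits are indexed by the dominant $\mu$ and have dimension $(2\rho,\mu)$. This number has constant parity on each coset of $Q$. Let $S_\mu$ be the orbit of $s_\mu$ under the loop group of the unipotent radical of $B$. The union of the $S_\mu$ with $(2\rho,\mu)\geq i$ is open, and those with $(2\rho,\mu)=i$ are closed in it.

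Let $T_H=(T^\vee)^I$, the diagonalizable group with character group $X$, and let $\ft=\on{Lie}T_H$. Under our assumptions $H$ is smooth, $H^\circ$ is split reductive with maximal torus $T_H^\circ$, and $H=H^\circ T_H$ (see \cite[\S4]{Z1}, \cite{ALRR1}). The roots of $T_H$ in $\fh$ generate $Q$, and the Weyl group is $W_0$. Since $Q$ is torsion free, $H$ is generated by $H^\circ$ and the central subgroup of $T_H$ with character group $X/Q$. Thus $\Rep(H)$ is a direct sum indexed by $X/Q$, and restriction identifies each summand with a summand of $\Rep(H^\circ)$.

The theory of Weyl modules and good filtrations \cite[II.4, II.B, II.E]{J1} therefore applies to $H$. We call $V\in\Rep(H)$ \emph{tilting} if it is $\La$-free and $V\otimes\Bbbk$ has both a good and a Weyl filtration. For $\La=\bbQ_\ell$ this is no condition. Tilting modules are stable under tensor product, those over $\Bbbk$ lift to $\La$, and $D^b\Rep(H)$ is the category of bounded complexes of tilting modules up to homotopy.

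\begin{thm}[\cite{Z1,Rz,ALRR2}]\label{satake}
There is a monoidal equivalence \eqref{abelian}, compatible with change of coefficients, with the following properties.

(i) $\rH^*(\Fl_v,\calS(V))=V$. The group $\rH^i_c(S_\mu,\calS(V))$ vanishes unless $i=(2\rho,\mu)$, in which case it is the $T_H$-weight space $V(\mu)$.

(ii) Let $\calZ$ be the nearby cycle functor from the Satake category of $G_{F^s}$ to $\calP_v$. The isomorphism $\rH^*\circ\calZ\simeq\rH^*$ identifies $\calZ$, as a monoidal functor, with restriction from $G^\vee$ to $H$.
\end{thm}

We record two consequences of admissibility. Both also hold for $\La=\bbQ_\ell$, where they are standard.

\begin{lem}\label{good}
There is an $H$-equivariant isomorphism $\fh\simeq\fh^*$. Let $U$ be a direct summand of a tensor product of tilting modules and symmetric powers of $\fh$ or $\fh^*$. Then $\rH^{>0}(H,U)=0$ and $U^H\otimes\Bbbk=(U\otimes\Bbbk)^H$.
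\end{lem}
\begin{proof}
The module $\fh$ is a sum of a trivial module, of copies of $\mathfrak{gl}_n$, and of simple Lie algebras in very good characteristic. Each has a perfect invariant form. The symmetric powers of each have good filtrations over $\Bbbk$ by \cite[\S4]{AJ}. Good filtrations pass to tensor products and summands \cite[II.4]{J1}. Hence $\rH^{>0}(H,U\otimes\Bbbk)=0$. The groups $\rH^i(H,U)$ are finitely generated, so Nakayama's lemma gives both claims.
\end{proof}

The injection $\xcoch(A)\to X$ has cokernel killed by $|\bar I|$. Hence $\xch(A)\otimes\La=\Hom(X,\La)=\ft$, and
\[R:=\bigoplus_m\rH^{2m}_A(\mathrm{pt},\La(m))=\Sym\ft.\]

\begin{lem}\label{RK}
The ring $R_K=\rH^*_K(\mathrm{pt},\La)$ equals $R^{W_0}$, and $R$ is free over it.
\end{lem}
\begin{proof}
The reductive quotient $\bar K$ of $K$ has maximal torus $A$ and Weyl group $W_0$. Since goodness depends only on the Weyl group, $\ell$ is good for $\bar K$. As $\ell$ is odd,
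\[\pi_1(\bar K)\otimes\bbZ_\ell=(\xcoch(A)\otimes\bbZ_\ell)_{W_0}=(X/Q)\otimes\bbZ_\ell,\]
and this is torsion free by admissibility. So $\ell$ is not a torsion prime for $\bar K$, and the lemma is a theorem of Borel (see also \cite{De}).
\end{proof}

For an $R$-module $M$ we put $M_\eta=M\otimes_R\on{Frac}R$, and similarly for $R\otimes\Bbbk$. Each Iwahori orbit in $\Fl_v$ is an affine space on which $A$ acts by roots of $(G,A)$. These roots are nonzero in $\ft\otimes\Bbbk$, because $2\in\Bbbk^\times$. So the localization theorem holds with coefficients in $\La$ and in $\Bbbk$. For $A$-equivariant complexes it gives
\begin{equation}\label{loc}
\begin{split}
\rH^*_A(\Fl_v,\calF)_\eta&=\bigoplus_{\mu\in X}M_\mu(\calF),\qquad M_\mu(\calF):=\rH^*_A(s_\mu^*\calF)_\eta=\rH^*_{A,c}(S_\mu,\calF)_\eta,\\
\Hom^*_A(\calF,\calG)_\eta&=\bigoplus_{\mu\in X}\Hom(M_\mu(\calF),M_\mu(\calG)).
\end{split}
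\end{equation}

\section{Tilting modules give parity sheaves}\label{parity}
In this section we transfer a theorem of Mautner and Riche from a split group to $G$. The principle that parity sheaves are governed by Bott--Samelson bimodules is due to Soergel \cite{So} and, in the affine case, to Fiebig \cite{Fi}. We give a direct proof of the form we need, since our $G$ may be wildly ramified.

Let $G'$ be the complex reductive group dual to $H^\circ$. By \cite{Ha}, the \'echelonnage root system of $G$ is the root system of $G'$. In other words, taking $v$ as origin identifies the reduced apartments of $G$ and $G'$ together with their walls. Both have affine Weyl group $W_{\mathrm{aff}}=Q\rtimes W_0$. Choose an alcove with vertex $v$, and let $\calI\subset K$ be its Iwahori subgroup.

For $x\in X$ let $j_x:O_x=\calI s_x\to\Fl_v$. Each coset $\Omega$ of $Q$ contains a unique $\nu$ such that $O_\nu$ is a point. For $x\in\Omega$, the dimension of $O_x$ is the least length of an element $w\in W_{\mathrm{aff}}$ with $w\nu=x$. The coset $\Omega$ maps bijectively onto a coset of $Q$ in the coweight lattice $X/X_{\mathrm{tor}}$ of $G'$. So it also indexes the Iwahori orbits in one component of the affine Grassmannian of $G'$.

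Recall from \cite{JMW1} that an $\calI$-constructible complex of $\Bbbk$-sheaves is \emph{even} if all its restrictions $j_x^*$ and $j_x^!$ have cohomology in even degrees only. A \emph{parity complex} is a sum of an even complex and a shifted even complex. Let $\calE_x$ be the indecomposable parity complex supported on $\overline{O}_x$ which extends $\Bbbk[\dim O_x]$. It is self-dual. Let $\calE'_x$ be its analogue for $G'$.

\begin{lem}\label{transfer}
For $x,y\in\Omega$, the stalks of $\calE_x$ and $\calE'_x$ at the points indexed by $y$ have the same graded dimension.
\end{lem}
\begin{proof}
In this proof $R$ stands for $R\otimes\Bbbk$. Let $(r_1,\dots,r_n)$ be a word in the simple reflections, with minimal parahorics $P_i\supset\calI$. Put
\[\pi:Y=P_1\times^{\calI}\cdots\times^{\calI}P_n/\calI\to\Fl_v,\quad (p_i)\mapsto p_1\cdots p_ns_\nu,\qquad\calB=\pi_*\Bbbk.\]
Each $P_i/\calI$ is a projective line, and $\calB$ is even by the argument of \cite[\S4.1]{JMW1}. For a shortest word carrying $\nu$ to $x$, the complex $\calB[n]$ is the sum of $\calE_x$ and of shifts of $\calE_y$ with $\dim O_y<\dim O_x$. The multiplicities of the shifts of $\calE_y$ in $\calB$ are the ranks of the maps induced by $j_y^!\calB\to j_y^*\calB$ on cohomology sheaves \cite[\S3]{JMW1}. By evenness, these maps are obtained by reducing
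\begin{equation}\label{form}
N_y^!:=\rH^*_A(O_y,j_y^!\calB)\longrightarrow N_y^*:=\rH^*_A(O_y,j_y^*\calB)
\end{equation}
modulo the augmentation ideal of $R$. Both modules are free, and by localization \eqref{form} is an inclusion of graded lattices in $M_y=M_y(\calB)$. By induction on $\dim O_x$, it suffices to describe these two lattices by data common to $G$ and $G'$.

Since $2$ is invertible, the projective bundle formula gives
\[M:=\rH^*_A(Y)=R\otimes_{R^{r_1}}R\otimes\cdots\otimes_{R^{r_n}}R.\]
The fixed points of $Y$ are indexed by $e\in\{0,1\}^n$. Restriction to the point $e$ sends $f_0\otimes\cdots\otimes f_n$ to $\prod_i r_1^{e_1}\cdots r_i^{e_i}(f_i)$. The summand $M_y\subset M_\eta$ corresponds to the $e$ with $r_1^{e_1}\cdots r_n^{e_n}\nu=y$. Thus $M$ and the decomposition $M_\eta=\bigoplus M_y$ are the same for both groups.

Let $Z$ be the union of $O_y$ and the orbits of smaller dimension, and let $U$ be the union of $O_y$ and the orbits of larger dimension. By evenness, all the long exact sequences attached to unions of orbits break into short exact sequences of free $R$-modules. In particular, the cohomology of $\calB$ with supports in $Z$ is a saturated submodule of $M$ and surjects onto $N_y^!$. Likewise $\rH^*_{A,c}(U,\calB)$ is a saturated submodule of $M$ and surjects onto $\rH^*_{A,c}(O_y,j_y^*\calB)=\epsilon_yN_y^*$, where $\epsilon_y$ is the product of the weights of $A$ on $O_y$. A saturated submodule is determined by its localization. Therefore
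\[N_y^!=\on{pr}_y\Big(M\cap\bigoplus_{s_z\in Z}M_z\Big),\qquad N_y^*=\epsilon_y^{-1}\on{pr}_y\Big(M\cap\bigoplus_{s_z\in U}M_z\Big).\]
Finally, let $(r'_1,\dots,r'_d)$ be a shortest word carrying $\nu$ to $y$. The factors of $\epsilon_y$ generate the $(-1)$-eigenlines in $\ft\otimes\Bbbk$ of the reflections $r'_1\cdots r'_i\cdots r'_1$. So $\epsilon_y$ is the same for both groups, up to a nonzero scalar.
\end{proof}

\begin{prop}\label{tilting}
If $V$ is tilting, then $\calS(V)\otimes^L\Bbbk$ is a sum of complexes $\calE_x$ with $O_x$ dense in a $K$-orbit.
\end{prop}
\begin{proof}
For $\Bbbk=\bbQ_\ell$, the decomposition theorem shows that $\calE_x$ is the intersection complex of $\overline O_x$, and the claim follows.

Let $\Bbbk=\bbF_\ell$. Let $\mu$ be dominant, with $O_x$ dense in $Ks_\mu$. Mautner and Riche \cite{MR} proved that the spherical parity sheaves on the affine Grassmannian of a complex reductive group are perverse in good characteristic. So $\calE'_x$ is perverse, and by Lemma \ref{transfer} and self-duality so is $\calE_x$.

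Take $Y$ for a shortest word carrying $\nu$ to $x$, and consider the direct image of $\Bbbk$ from $K\times^{\calI}Y$. It is a summand of the complex $\calB$ for the word obtained by prefixing a reduced word of the longest element of $W_0$. It is therefore a $K$-equivariant parity complex with support $\overline O_x$. Hence $\calE_x$ is a summand of one of its perverse cohomology sheaves, and $\calE_x=\calS(V')$ for some representation $V'$ over $\Bbbk$.

We check that $V'$ is tilting, following \cite{JMW2}. Let $j$ be the inclusion of $Ks_\lambda$ and $\Delta=j_!\Bbbk[(2\rho,\lambda)]$. The sheaf ${}^p\rH^0\Delta$ is the projective cover of the intersection complex among the objects of $\calP_v$ over $\Bbbk$ supported on $\overline{Ks_\lambda}$. So it corresponds to the Weyl module of highest weight $\lambda$. As $\Delta$ lies in nonpositive perverse degrees, $\Ext^1({}^p\rH^0\Delta,\calE_x)$ injects into $\Hom_K(\Delta,\calE_x[1])$. This group vanishes by parity and Lemma \ref{RK}. Thus $V'$ has a good filtration \cite[II.4.16]{J1}, and dually a Weyl filtration. It is the indecomposable tilting module of highest weight $\mu$. Since $\mu$ was arbitrary, we are done.
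\end{proof}

\begin{cor}\label{even}
Let $V,W$ be tilting. Then $\Hom^*_K(\calS(V),\calS(W))$ is a free $R_K$-module concentrated in even degrees, and its formation commutes with reduction to $\Bbbk$. Extending scalars to $R$ gives $\Hom^*_A(\calS(V),\calS(W))$.
\end{cor}
\begin{proof}
On a given component, the two sheaves have the same parity. So the non-equivariant Hom groups over $\Bbbk$ are even \cite[\S2]{JMW1}, and those over $\La$ are even and free. By Lemma \ref{RK} the spectral sequences computing the equivariant groups degenerate.
\end{proof}

\section{Identification of the extensions between parity sheaves}\label{ext}
Let $\Par\subset\calD_v$ be the full $\infty$-subcategory of finite sums of objects $\calS(V)\{m\}$, with $V$ tilting and $m\in\bbZ$. Let $\calX$ be the ordinary category of graded $H$-equivariant $\Sigma$-modules that are finite sums of modules $V\otimes\Sigma\{m\}$, with $V$ tilting. Both are additive and monoidal.

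\begin{prop}\label{homotopy}
There is a $\La$-linear monoidal equivalence $\calX\simeq h\Par$ which commutes with $\{1\}$ and extends $\calS$ on tilting modules.
\end{prop}

We will embed both categories in the category of graded $R$-modules. By Theorem \ref{satake} (i), there is a canonical isomorphism $\rH^*_{A,c}(S_\mu,\calS(V))=V(\mu)\otimes R$. So for $\La$-free $V,W$, the functor $\bigoplus_\mu\rH^*_{A,c}(S_\mu,-)$ gives maps
\[\Phi:\Hom_K(\calS(V),\calS(W)\{m\})\to\Hom_{T_H}(V,W)\otimes\Sym^m\ft,\]
compatible with composition. For split groups, such equivariant weight functors are studied in \cite{YZ,GR}.

\begin{lem}\label{monoidal}
We have $\Phi(f\star g)=\Phi(f)\otimes\Phi(g)$.
\end{lem}
\begin{proof}
Let $\calF=\calS(V)$ and $\calG=\calS(W)$, with $V,W$ free over $\La$. We may assume that each is supported on one component. By parity, $\rH^*_K(\calF)$ is free over $R_K$ with reduction $V$, and $\rH^*_A(\calF)=R\otimes_{R_K}\rH^*_K(\calF)$.

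As the cohomology of a sheaf on $K\backslash LG/K$, the group $\rH^*_K(\calF)$ has a left and a right $R_K$-action. They agree after restriction to each $s_\mu$, because $T(F)$ centralizes $A$. Hence they agree, by \eqref{loc}. The external product of classes therefore defines an $R$-linear map
\begin{equation}\label{cup}
\rH^*_A(\calF)\otimes_R\rH^*_A(\calG)\to\rH^*_A(\calF\star\calG),
\end{equation}
natural for $K$-equivariant morphisms of all even degrees.

We claim that \eqref{cup} reduces, modulo the augmentation ideal, to the identity of $V\otimes W$. We may invert $\ell$. Every representation of $H$ is then a summand of a representation of $G^\vee$, so we may assume that $\calF=\calZ(\calF')$ and $\calG=\calZ(\calG')$. For the split group $G_{F^s}$, the claim is the known agreement of the monoidal structures on $\rH^*$ given by fusion and by equivariant cohomology \cite[\S5.2]{Z2}. Now an equivariant class of $\calF'$ is a morphism from the constant sheaf to a shift of $\calF'$. Applying nearby cycles, and composing with the canonical map from the constant sheaf to its nearby cycles, we get an equivariant class of $\calF$. This operation lifts $\rH^*(\calF')\simeq\rH^*(\calF)$. It commutes with external products, because the monoidal structure of $\calZ$ is given by the K\"unneth map and proper base change. Every ordinary class lifts to an equivariant one, so the claim follows from Theorem \ref{satake} (ii).

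Let $\on{Fil}^i$ be the compactly supported $A$-equivariant cohomology of $\calF$ on $\bigcup_{(2\rho,\mu)\geq i}S_\mu$. By parity these groups form a filtration of $\rH^*_A(\calF)$, with
\[\on{gr}^i=\bigoplus_{(2\rho,\mu)=i}V(\mu)\otimes R.\]
As the graded pieces are free, $\on{Fil}^i$ is the intersection of $\rH^*_A(\calF)$ with $\bigoplus_{(2\rho,\mu)\geq i}M_\mu(\calF)$. Restricting to the fixed points of the convolution space, we see that \eqref{cup} sends $M_\mu(\calF)\otimes M_\lambda(\calG)$ into $M_{\mu+\lambda}(\calF\star\calG)$. So it respects the filtrations. The induced map $\on{gr}^i\otimes_R\on{gr}^j\to\on{gr}^{i+j}$ is a graded map between free modules generated in degree $i+j$. It is thus determined by its reduction, which we have identified. The lemma now follows from the naturality of \eqref{cup}.
\end{proof}

On the dual side, regard $\ft^*$ as the zero weight space of $\fh^*$. Restriction of polynomial functions from $\fh^*$ to $\ft^*$ gives maps
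\[\Psi:(\Hom(V,W)\otimes\Sigma^m)^H\to\Hom_{T_H}(V,W)\otimes\Sym^m\ft,\]
compatible with composition and tensor product.

\begin{lem}\label{saturated}
For $V,W$ tilting, the maps $\Phi$ and $\Psi$ are injective and have torsion-free cokernels.
\end{lem}
\begin{proof}
Both are maps of finite free $\La$-modules, so it suffices to prove that they are injective over $\Bbbk$. For $\Phi$ this follows from Lemma \ref{RK}, Corollary \ref{even} and \eqref{loc}. For $\Psi$, note that the coroots are nonzero in $\ft\otimes\Bbbk$. The action map $H\times\ft^*\to\fh^*$ is smooth at $(1,\xi)$ if no coroot vanishes on $\xi$. So it is dominant over $\Bbbk$, and an equivariant polynomial map that vanishes on $\ft^*$ is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{homotopy}]
By Lemmas \ref{monoidal} and \ref{saturated}, it is enough to show that $\Phi$ and $\Psi$ have the same image. Both images are saturated, so we may assume that $\La=\bbQ_\ell$.

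First we show that $\on{Im}\Psi\subset\on{Im}\Phi$, using an equivariant Chern class as in \cite{YZ}. Choose a faithful representation of $G$ and a $\underline G_v$-stable lattice $L$ in it. Write $L=\bigoplus L_\chi$ for the decomposition under $A$. The relative determinant of $gL$ and $L$ is a $K$-equivariant line bundle on $\Fl_v$. If $g\in T(F)$ represents $s_\mu$, then $A$ acts on the fiber at $s_\mu$ by $\sum_\chi\on{val}\det(g|L_\chi[t^{-1}])\,\chi$, up to a global sign. Again up to a global sign, this is
\[\kappa(\mu)=\sum_\chi\on{rk}(L_\chi)\,(\chi,\mu)\,\chi\in\ft,\qquad\mu\in X\otimes\bbQ=\xcoch(A)\otimes\bbQ.\]
The map $\kappa:\ft^*\to\ft$ comes from a positive definite $W_0$-invariant form. So it extends to an $H$-equivariant isomorphism $\kappa:\fh^*\simeq\fh$.

The Chern class of this bundle is a morphism $c_V:\calS(V)\to\calS(V)\{1\}$. By \eqref{loc}, $\Phi(c_V)$ acts on $V(\mu)$ by $\kappa(\mu)$. In other words, it is the function on $\ft^*$ which sends $\xi$ to the action of $\kappa(\xi)$ on $V$. Take $V$ faithful. Tensor $c_V$ with $V^*$, precompose with the coevaluation, and compose with an equivariant projection $V\otimes V^*\to\fh$ and with $\kappa^{-1}$. By Lemma \ref{monoidal} we obtain a morphism
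\[c:\calS(\La)\to\calS(\fh^*)\{1\}\]
such that $\Phi(c)$ is the inclusion $\ft^*\to\fh^*$. Any element of $(\Hom(V,W)\otimes\Sigma^m)^H$ has the form $\xi\mapsto u(-\otimes\xi^{\otimes m})$ for some $u\in\Hom_H(V\otimes(\fh^*)^{\otimes m},W)$. Its image under $\Psi$ is $\Phi(\calS(u)\circ(\mathrm{id}\star c^{\star m}))$. This proves the inclusion.

It remains to compare dimensions. By duality and semisimplicity we may take $V$ trivial and $W$ irreducible of highest weight $\mu$. If $\mu\notin Q$, both sides vanish. If $\mu\in Q$, then
\[\Hom^*_K(\calS(\La),\calS(W))\simeq\rH^*(s_0^!\calS(W))\otimes R^{W_0}\]
as graded spaces. By Lemma \ref{transfer} this has the same graded dimension as its analogue for $G'$. By \cite{BF}, that analogue is $(W\otimes\Sym(\fh[-2]))^{H^\circ}$. As $\mu\in Q$, the invariants under $H^\circ$ and under $H$ coincide.
\end{proof}

Next we construct a substitute for the Frobenius.

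\begin{lem}\label{galois}
There are an automorphism $\sigma$ of $k$, whose $\ell$-adic cyclotomic character has infinite order, and a $\sigma$-semilinear automorphism of $LG$ preserving $K$, with the following property. The functor $\sigma^*$ preserves $\Par$, and on $h\Par$ it is isomorphic to the identity as a monoidal functor commuting with $\{1\}$.
\end{lem}
\begin{proof}
Let $\tilde F/F$ be the splitting field of $G$. Then $G$ is obtained from a pinned Chevalley group over $\tilde F$ by descent along pinned automorphisms, compatibly with $B$ and $T$. By Krasner's lemma $\tilde F=F[y]/(f)$ for some $f\in k[t][y]$. The coefficients of $f$ generate a finitely generated field $k_0$, whose cyclotomic character has infinite image. Choose $\sigma\in\Aut(k/k_0)$ on which this character has infinite order.

The automorphism $\sigma$ acts on $F$ through the coefficients, and extends to $\tilde F$ by fixing $y$. After replacing it by a power, it commutes with $\on{Gal}(\tilde F/F)$. It then acts semilinearly on $G$, preserves the pinning, and acts trivially on $\xcoch(T)$. It fixes the point of the apartment defined by the pinning, hence the whole apartment. So it preserves $K$, $A$ and every $S_\mu$.

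By transport of structure, the isomorphism $\rH^*\circ\sigma^*\simeq\rH^*$ on $\calP_v$ is monoidal and respects the weight spaces. So $\sigma^*$ is given by an automorphism of $H$ which is trivial on $T_H$. As $H=H^\circ T_H$, this is conjugation by a $\La$-point of the maximal torus of the adjoint group. After replacing $\sigma$ by a further power, this point lifts to $T_H(\La)$. We get a monoidal isomorphism $u:\sigma^*\simeq\mathrm{id}$ on $\calP_v$, which acts on each $V(\mu)$ by a scalar depending only on $\mu$.

Extend $u$ to the objects $\calS(V)\{m\}$ by the canonical isomorphism $\sigma^*\La(m)=\La(m)$. Let $g:\calS(V)\to\calS(W)\{m\}$. Since $\sigma$ acts trivially on $\rH^{2m}_A(\mathrm{pt},\La(m))$, the morphisms $\sigma^*g$ and $g$ induce the same element of $\Hom_{T_H}(V,W)\otimes\Sym^m\ft$. This element commutes with the scalars given by $u$. As $\Phi$ is injective, $u$ is natural with respect to $g$.
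\end{proof}

\section{The obstruction groups are torsion free}\label{center}
This section concerns only the dual side.

For a small additive $\infty$-category $\calY$, let $\widehat\calY$ be the category of additive presheaves of spectra on it. It contains $\calY$ as a full subcategory of compact generators. By Lemma \ref{good} there are no higher extensions between objects of $\calX$. Hence $\widehat\calX$ is the category of $\Sigma$-modules in $\on{Ind}D^b\Rep(H\times\mathbb G_m)$. It is a commutative algebra over $\Modgr$, the derived $\infty$-category of graded $\La$-modules. Define its center and the self-extensions of the unit by
\[\fZ=\on{Fun}_{\widehat\calX\otimes\widehat\calX}(\widehat\calX,\widehat\calX),\qquad Z_m=\RHom_\fZ(\mathbf 1,\mathbf 1\{m\}).\]
Here the tensor product is over $\Modgr$ and functors preserve colimits.

\begin{thm}\label{torsionfree}
For every $n\geq1$, the $\La$-module $\rH^{2n+3}(Z_{-n})$ is torsion free.
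\end{thm}

We may assume that $\La=\bbZ_\ell$. The proof reduces to the following lemma, in which we regard $\wedge^2\fh$ as the antisymmetric part of $\fh\otimes\fh$, and $\Sym\fh^*$ as the polynomial functions on $\fh$.

\begin{lem}\label{coker}
The following map has torsion-free cokernel:
\[d:(\wedge^2\fh\otimes\Sym^n\fh^*)^H\to(\fh\otimes\fh\otimes\Sym^{n+1}\fh^*)^H,\qquad (dr)(y)=(1\otimes\on{ad}y)\,r(y).\]
\end{lem}
\begin{proof}
We use Kostant's theory over $\overline\bbF_\ell$, which is valid for admissible $\ell$; see \cite[\S\S2--3]{Ri} and \cite[\S7]{J2}. The invariant functions on $\fh$ form a polynomial ring on homogeneous generators $p_1,\dots,p_a$. At a regular element $y$, their gradients $\nabla p_i(y)\in\fh^*\simeq\fh$ form a basis of the centralizer $\fh_y$. The non-regular elements have codimension at least two. We take the $p_i$ over $\bbF_\ell$, and lift them to invariants over $\bbZ_\ell$ by Lemma \ref{good}. By invariance $[y,\nabla p_i(y)]=0$ over $\bbZ_\ell$.

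Suppose that $dr=\ell u$, and let $\bar r$ be the reduction of $r$. Then $\bar r(y)\in\fh\otimes\fh_y$, so $\bar r(y)\in\wedge^2\fh_y$ by antisymmetry. On the regular locus we can therefore write
\[\bar r=\sum_{i<j}\bar f_{ij}\,\nabla p_i\wedge\nabla p_j\]
for unique regular functions $\bar f_{ij}$. They extend to all of $\fh$. By uniqueness they are homogeneous, invariant and defined over $\bbF_\ell$. Lift them to homogeneous invariants $f_{ij}$ over $\bbZ_\ell$, and put $r_0=\sum f_{ij}\nabla p_i\wedge\nabla p_j$. Then $dr_0=0$, and $r-r_0=\ell r'$ with $r'$ invariant. So $u=dr'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsionfree}]
We first make $\fZ$ explicit, in the manner of \cite{BFN}. The category $\widehat\calX\otimes\widehat\calX$ is the analogue of $\widehat\calX$ for $H\times H$, since external products of tilting modules generate the latter. The product functor to $\widehat\calX$ is pullback along the diagonal of $\fh^*/H$. Its right adjoint preserves colimits, is conservative, and satisfies the projection formula. It sends the unit to
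\[L_0=\La[H]\otimes\Sigma=\La[H\times\fh^*],\]
which is a $\Sigma\otimes\Sigma$-algebra through $(h,\xi)\mapsto(\xi,h\xi)$. So $\widehat\calX$ is the category of $L_0$-modules in $\widehat\calX\otimes\widehat\calX$. By \cite[Theorem 4.8.4.1]{HA}, $\fZ$ is then the category of modules in $\widehat\calX$ over
\[L=L_0\otimes^L_{\Sigma\otimes\Sigma}\Sigma.\]
This is the Koszul algebra over $L_0$ with odd generators $\epsilon_x$ of weight one, linear in $x\in\fh$, and with differential
\[\partial\epsilon_x=f_x,\qquad f_x(h,\xi)=\langle h\xi-\xi,x\rangle.\]
The unit of $\fZ$ is $\Sigma$, on which $L$ acts by evaluation at $h=1$. Both $L$ and $\Sigma$ are bounded. So $Z_{-n}$ is $\RHom_L(\Sigma,\Sigma\{-n\})$, computed in the ordinary derived category of graded $H$-equivariant $L$-modules.

The $f_x$ vanish at $h=1$. Hence $L'=L\otimes_{L_0}\Sigma$ is the exterior algebra over $\Sigma$ on the $\epsilon_x$, with zero differential. Adjoining divided power variables $\gamma_x$ with $\partial\gamma_x=\epsilon_x$ gives an equivariant resolution of $\Sigma$. It has an increasing filtration with graded pieces $L'\otimes\Gamma^i\fh[2i]$, where $\Gamma^i\fh=(\Sym^i\fh^*)^*$ has weight $i$. Apply $\RHom_L(-,\Sigma\{-n\})$. Only the pieces with $i=n+m$, $m\geq0$, contribute. We find that $C=Z_{-n}[2n]$ has a complete decreasing filtration $C=C_0\leftarrow C_1\leftarrow\cdots$ with $C_m/C_{m+1}=Y_m[-2m]$, where
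\[Y_m=\mathrm R\Gamma\big(H,\ \RHom_{\La[H]}(\La,\La)\otimes\Sigma^m\otimes\Sym^{n+m}\fh^*\big).\]
As $H$ is smooth, $\Ext^b_{\La[H]}(\La,\La)=\wedge^b\fh$. For $b\leq2$ this is a summand of $\fh^{\otimes b}$, because $\ell$ is odd. Lemma \ref{good} and the hypercohomology spectral sequence now give
\begin{equation}\label{Y}
\rH^b(Y_m)=(\wedge^b\fh\otimes\Sigma^m\otimes\Sym^{n+m}\fh^*)^H\qquad\text{for }b\leq3.
\end{equation}
The complex $C_2$ lies in degrees $\geq4$. So $\rH^3(C_1)$ injects into $\rH^1(Y_1)$, and we have an exact sequence
\[\rH^2(Y_0)\to\rH^3(C_1)\to\rH^3(C)\to\rH^3(Y_0).\]
The last term is torsion free by \eqref{Y}. It remains to show that the connecting map $\rH^2(Y_0)\to\rH^1(Y_1)$ has torsion-free cokernel. We claim that it is $\pm d$, so that Lemma \ref{coker} applies.

By \eqref{Y} we may compute this map after forgetting the equivariance. We may then replace $H$ by a neighborhood of the unit section on which that section is cut out by a regular sequence $(z_a)$. Let $(\eta_a)$ be the basis of $\fh$ dual to $(dz_a)$, and let $x$ run through a basis of $\fh$, with dual basis $x^*$. Write $f_x=\sum_az_ag_{a,x}$. Differentiating at $h=1$ gives $g_{a,x}|_{h=1}=[x,\eta_a]\in\Sigma^1$. The Tate resolution of $\Sigma$ over $L$ has odd variables $e_a$ and divided power variables $\gamma_x$, with
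\[\partial e_a=z_a,\qquad\partial\gamma_x=\epsilon_x-\sum_ag_{a,x}e_a.\]
Setting $z_a=e_a=0$ is a filtered quasi-isomorphism onto the resolution used above. Applying $\Hom_L(-,\Sigma)$ to the Tate resolution gives $\wedge^\bullet\fh\otimes\Sigma\otimes\Sym\fh^*$, with differential
\[\pm\sum_{a,x}\frac{\partial}{\partial\eta_a}\otimes[x,\eta_a]\otimes x^*.\]
On $\wedge^2\fh\otimes\Sym^n\fh^*$ this is $\pm d$.
\end{proof}

\begin{rmk}
The modules $\wedge^b\fh$ need not have good filtrations for $b\geq\ell$, and we say nothing about the higher cohomology of $Z_{-n}$. Since only $b\le2$ is needed, the proof requires no lower bound on $\ell$ in terms of the rank.
\end{rmk}

\section{Deformations of the monoidal category $\calX$}\label{deform}
We now show that a deformation of $\calX$ which is fixed by a Frobenius-like automorphism is trivial. The use of Postnikov towers follows Goerss--Hopkins theory in the form of \cite{PV}. The relation between deformations and centers is that of \cite{Fr}.

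A \emph{test algebra} is a connective commutative algebra $C$ in $\Modgr$ with $\pi_0C=\La$. Among test algebras, $\La$ is both initial and final. Let $\Fr(C)$ be the $\infty$-category of $C$-modules that are finite sums of modules $C\{m\}$. A \emph{$C$-category} is a module over $\Fr(C)$ in the symmetric monoidal $\infty$-category of small $\infty$-categories with finite coproducts \cite[\S4.8.1]{HA}. It is automatically additive. Let $\Mon(C)$ be the $\infty$-category of associative algebras in $C$-categories.

Two objects of a $C$-category $\calY$ have a connective $C$-module of morphisms $\uHom(Y,Y')$, whose weight $m$ part has underlying space $\on{Map}(Y,Y'\{m\})$. For a map $C\to C'$, the base change $\calY_{C'}$ is the full subcategory of $C'$-modules in $\widehat\calY$ on the objects $Y\otimes_CC'$, $Y\in\calY$. Its morphism modules are
\begin{equation}\label{bc}
\uHom(Y,Y')\otimes_CC'.
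\end{equation}
In particular $h\calY=h\calY_{C'}$.

We have $\calX\in\Mon(\La)$. Let $\Def(C)$ be the fiber over $\calX$ of the map of spaces $\Mon(C)^\simeq\to\Mon(\La)^\simeq$. It is pointed by $\calX_C$, functorially in $C$, and $\Def(\La)$ is contractible.

\begin{lem}\label{glue}
Let $C=C_1\times_{C_3}C_2$ be a fiber product in which all four terms are test algebras. Then $\Def(C)\to\Def(C_1)\times_{\Def(C_3)}\Def(C_2)$ is an inclusion of connected components.
\end{lem}
\begin{proof}
For $\calY\in\Mon(C)$, the functor $\calY\to\calY_{C_1}\times_{\calY_{C_3}}\calY_{C_2}$ is fully faithful by \eqref{bc}. It is essentially surjective because all four categories have the same homotopy category. Base change is left adjoint to restriction of scalars. It follows that $\Mon(C)\to\Mon(C_1)\times_{\Mon(C_3)}\Mon(C_2)$ is fully faithful. Now take fibers over $\calX$.
\end{proof}

\begin{lem}\label{tangent}
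Let $N=\La\{-n\}[j]$ with $n,j\geq1$, and let $\La\oplus N$ be the trivial square-zero extension. For $i\geq1$ there is an isomorphism of groups
\[\pi_i\Def(\La\oplus N)\simeq\rH^{j+3-i}(Z_{-n}).\]
The automorphism of $N$ given by $c\in\La^\times$ acts on this group as multiplication by $c$.
\end{lem}
\begin{proof}
We have $\La\oplus N=\La\times_{\La\oplus N[1]}\La$. Applying Lemma \ref{glue} three times gives
\[\pi_i\Def(\La\oplus N)=\pi_{i+3}\Def(C),\qquad C=\La\oplus N[3].\]

Let $\calY=\calX_C$. Algebra maps $\calY\to\calY$ are the same as extensions of the right $\calY$-module $\calY$ to a bimodule \cite[Corollary 4.8.5.6]{HA}. So the double loop space of $\Mon(C)^\simeq$ at $\calY$ is the fiber of the map from bimodule automorphisms of $\calY$ to right module automorphisms of $\calY$. The right module endofunctors of $\calY$ form the category $\calY$. The bimodule endofunctors form a full subcategory of those of $\widehat\calY$, that is, of the category $\fZ_C$ of $C$-modules in $\fZ$. Taking loops once more,
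\[\Omega^3_\calY\Mon(C)^\simeq=\on{fib}\big(\Aut_{\fZ_C}(\mathbf 1\otimes C)\to\Aut_\calY(\mathbf 1)\big).\]
The same formula holds with $\La$ in place of $C$.

The endomorphism complex of $\mathbf 1\otimes C$ in $\fZ_C$ is $Z_0\oplus Z_{-n}[j+3]$. The endomorphisms of $\mathbf 1$ in $\calY$ are the weight zero part of $\Sigma^H\otimes C$. This is $\La$, as it is for $\calX$, because $\Sigma$ has no negative weights. Therefore the identity component of $\Omega^3\Def(C)$ is that of $\Omega^\infty(Z_{-n}[j+3])$. This gives the isomorphism. All identifications are natural in $N$, which gives the last assertion.
\end{proof}

\begin{prop}\label{formal}
Let $E$ be a test algebra without odd homotopy, such that $\pi_{2n}E\simeq\La\{-n\}$ for all $n\geq0$. Let $\sigma$ be an automorphism of $E$ which acts on $\pi_{2n}E$ by $q^n$, where $q\in\La^\times$ has infinite order. Let $\calY\in\Def(E)$ be a point whose connected component is fixed by $\sigma$. Then the projection $\calY\to\calY_\La\simeq\calX$ has a section in $\Mon(\La)$.
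\end{prop}
\begin{proof}
Put $E_n=\tau_{\leq2n}E$ and $N_n=(\pi_{2n}E)[2n+1]$. The Postnikov tower consists of square-zero extensions \cite[\S7.4.1]{HA}, so there are fiber products
\[E_n=E_{n-1}\times_{\La\oplus N_n}\La,\]
functorial for automorphisms of $E$. Put $D_n=\Def(E_n)$ and $\Ob_n=\Def(\La\oplus N_n)$. By Lemma \ref{glue}, $D_n$ is a union of components of the fiber of a pointed map $\delta_n:D_{n-1}\to\Ob_n$. In particular there is an exact sequence
\begin{equation}\label{les}
\pi_2\Ob_n\to\pi_1D_n\to\pi_1D_{n-1}\xrightarrow{\ \delta_n\ }\pi_1\Ob_n.
\end{equation}
By Lemma \ref{tangent} and Theorem \ref{torsionfree}, the module $\pi_1\Ob_n=\rH^{2n+3}(Z_{-n})$ is torsion free.

We first show that the last map in \eqref{les} is zero. Multiplication by $2^m$ in weight $m$ is a symmetric monoidal automorphism of the identity functor of $\Modgr$. It defines an automorphism $\theta$ of $E$. By Lemma \ref{tangent}, $\theta$ acts on $\pi_i\Ob_j$ by $2^j$ for $i\geq1$. For $1\leq j\leq n$ let $\Gamma_j$ be the kernel of $\pi_1D_{n-1}\to\pi_1D_{j-1}$. Then $\Gamma_1=\pi_1D_{n-1}$ and $\Gamma_n=1$. Suppose that $j<n$ and that $\delta_n$ kills $\Gamma_{j+1}$. By \eqref{les}, $\Gamma_j/\Gamma_{j+1}$ is a subquotient of $\pi_2\Ob_j$. So $\theta(g)\equiv g^{2^j}$ modulo $\Gamma_{j+1}$ for $g\in\Gamma_j$, and
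\[2^n\delta_n(g)=\delta_n(\theta g)=2^j\delta_n(g).\]
Hence $\delta_n(g)=0$. The claim follows by descending induction on $j$.

Let $y_n\in D_n$ be the image of $\calY$. We construct compatible paths $\gamma_n$ from the base point to $y_n$. There is nothing to do for $n=0$. Suppose that $\gamma_{n-1}$ is given. The point $y_n$ provides a path from $\delta_n(y_{n-1})$ to the base point of $\Ob_n$. Composing it with $\delta_n(\gamma_{n-1})$ gives a class $o\in\pi_1\Ob_n$, and $\gamma_{n-1}$ lifts to a path $\gamma_n$ exactly when $o=0$. By the previous paragraph, $o$ is independent of $\gamma_{n-1}$. It therefore depends only on the component of $y_n$. This component is fixed by $\sigma$, so $o=\sigma(o)=q^no$. By torsion freeness $o=0$.

The paths $\gamma_n$ give compatible morphisms $\calX\to\calX_{E_n}\simeq\calY_{E_n}$ in $\Mon(\La)$, lifting the identity of $\calX$. By \eqref{bc}, the functor $\calY\to\calY_{E_n}$ is an equivalence on homotopy categories, and an isomorphism on $\pi_{\leq2n}$ of mapping spaces. So $\calY=\varprojlim\calY_{E_n}$, and the limit of these morphisms is the required section.
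\end{proof}

\section{Construction of the equivalence}\label{proof}
We apply Proposition \ref{formal} to the category $\Par$.

\begin{proof}[Proof of Theorem \ref{main}]
Identify $D(\La)$ with the derived category of sheaves on $\on{Spec}k$. Since only even shifts occur, $\La\{m\}\mapsto\La(m)[2m]$ defines a symmetric monoidal functor on chain complexes, and hence
\[\on{sh}:\Modgr\to D(\La).\]
Its right adjoint sends $\La$ to a commutative algebra with $\La(m)[2m]$ in weight $m$. Let $E$ be the connective cover of this algebra. It is a test algebra with $\pi_*E=\La[\tau]$, where $\tau$ has homological degree two and weight one. The symmetric monoidal functor $N\mapsto\on{sh}(N)\otimes_{\on{sh}(E)}\La$ identifies $\Fr(E)$ with the full subcategory of $D(\La)$ of finite sums of the $\La(m)[2m]$, as one checks on mapping spaces. Since $\calD_v$ is a $\La$-linear monoidal category, this makes $\Par$ an object of $\Mon(E)$.

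For $\calF,\calG\in\Par$ and $i\geq0$, the weight $m$ part of $\pi_i\uHom(\calF,\calG)$ is $\Hom_K(\calF,\calG(m)[2m-i])$. By Corollary \ref{even} it vanishes for odd $i$. It follows that
\[\pi_*\uHom(\calF,\calG)=\pi_0\uHom(\calF,\calG)\otimes\La[\tau].\]
By \eqref{bc}, $\Par_\La$ is therefore the ordinary category $h\Par$. So Proposition \ref{homotopy} makes $\Par$ a point of $\Def(E)$.

Let $\sigma$ be as in Lemma \ref{galois}. It acts compatibly on $\calD_v$ and on the sheaves on $\on{Spec}k$. The functor $\on{sh}$ is $\sigma$-invariant, because the Tate twists are defined over the prime field. So $\sigma$ acts on $E$, and on $\Par$ semilinearly over $E$. It acts on $\pi_{2n}E=\La(n)$ by $q^n$, where $q$ has infinite order. By Lemma \ref{galois}, the induced automorphism of $\Par_\La$ is isomorphic to the identity in $\Mon(\La)$. This says that $\sigma$ fixes the component of $\Par$ in $\Def(E)$.

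Proposition \ref{formal} now gives a monoidal functor
\[s:\calX\to\Par\subset\calD_v\]
which lifts the equivalence of Proposition \ref{homotopy}. It is linear over $\Fr(\La)$, acting on $\calD_v$ through $\on{sh}$. Fix an isomorphism $\La(1)\simeq\La$, and let $\mathcal C$ be the category of compact objects of $\widehat\calX\otimes_{\Modgr,\on{sh}}D(\La)$. Then $s$ extends to an exact $\La$-linear monoidal functor $\mathcal C\to\calD_v$. For $Y,Y'\in\calX$ we have
\[\RHom_{\mathcal C}(Y,Y')=\bigoplus_m\Hom_\calX(Y,Y'\{m\})[-2m].\]
By Proposition \ref{homotopy} and Corollary \ref{even}, the map from this complex to $\RHom_{\calD_v}(sY,sY')$ is a quasi-isomorphism. The objects of $\calX$ generate $\mathcal C$ as a thick subcategory. Their images generate $\calD_v$, because tilting modules generate $D^b\Rep(H)$ and the perverse $t$-structure is bounded. So $\mathcal C\simeq\calD_v$.

The same reasoning applies to the functor $\calX\to\Perf^H(\Sym(\fh[-2]))$ induced by $\on{sh}$, with Lemma \ref{good} computing the Hom complexes. This gives $\mathcal C\simeq\Perf^H(\Sym(\fh[-2]))$, and hence the equivalence of the theorem.

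We now have two exact functors $D^b\Rep(H)\to\calD_v$. One sends $V$ to the image of $V\otimes\Sym(\fh[-2])$. The other is the realization functor extending $\calS$. They agree on tilting modules, since they do so in the homotopy category and mapping spaces between perverse sheaves are discrete. An exact functor on the $\infty$-category of bounded complexes of tilting modules is determined by its restriction to tilting modules. So the two functors are isomorphic.

This proves the theorem for $\bbQ_\ell$ and $\bbZ_\ell$. For $\bbF_\ell$, tensor the equivalence with $\Perf(\bbF_\ell)$ over $\Perf(\bbZ_\ell)$. On each side, reduction of coefficients is monoidal, commutes with the formation of Hom complexes, and sends the tilting generators to generators. So on each side the result is the corresponding category over $\bbF_\ell$. The compatibility with $\calS$ follows as before.
\end{proof}

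\begin{proof}[Proof of Corollary \ref{cor}]
In $\Perf^H(\Sym(\fh[-2]))$, the Hom complex between the modules induced from $V$ and $W$ is $\bigoplus_m\RHom_H(V,W\otimes\Sym^m\fh)[-2m]$. This gives (i). For (ii), this category depends only on $H$. If $H$ is connected and $\ell$ is admissible for $G$, then $\ell$ is also admissible for the split group over $F$ dual to $H$, so the theorem applies to both groups.
\end{proof}

\end{document}
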